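# Sharp asymptotics for clique covers, set representations and the Prague dimension of random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics, including the leading constant, of the $k$-representation number of $G(n,p)$ for fixed $p$ and all $1\le k\le n^{o(1)}$. The case $k=1$ is the clique cover number, which was known only up to a constant factor. For growing $k$, even the order of magnitude was unknown. We also determine the asymptotics of the Prague dimension of $G(n,p)$ for every fixed $p$, and of its clique partition number for $p\le0.55$.

## 1. Introduction

A *$k$-cover* of a graph $G$ is a list of vertex sets, repetitions allowed, such that a pair of vertices lies in at least $k$ of the sets if and only if it is an edge. The least length of a $k$-cover is the *$k$-representation number* $\theta_k(G)$. Equivalently, it is the least number of labels with which the vertices can be given label sets so that adjacency means sharing at least $k$ labels. The case $\theta_1$ is the *clique cover number* of Erdős, Goodman and Pósa [4].

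We also consider the following parameters.

- $\mathrm{cp}(G)$ is the least number of cliques that partition the edges of $G$.
- $\mathrm{cc}_\Delta(G)$ is the least $d$ such that some clique cover uses each vertex at most $d$ times.
- $\mathrm{cc}'(G)$ is the least number of colours in a coloured clique cover in which cliques of the same colour are vertex-disjoint. Clearly $\mathrm{cc}_\Delta\le \mathrm{cc}'$.
- The *Prague dimension* $\dim_P(G)$ is the least $d$ such that $G$ is an induced subgraph of a direct product of $d$ complete graphs. It satisfies $\mathrm{cc}'(\overline G)\le\dim_P(G)\le \mathrm{cc}'(\overline G)+1$; see [8, §1.2].

Throughout, $p\in(0,1)$ is fixed, $q=1-p$, $N=\binom n2$, logarithms are natural, and $h(p)=-p\log p-q\log q$. "Whp" means with probability tending to 1.

### Previous results

Bollobás, Erdős, Spencer and West [2] proved that whp
$$\theta_1(G(n,1/2))\ge(1-o(1))\frac{n^2}{4\log_2^2n}=(0.1201\ldots-o(1))\frac{n^2}{\log^2n}.$$
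Frieze and Reed [5] showed that $\theta_1(G(n,p))=\Theta(n^2/\log^2n)$ whp. Eaton and Grable [3] obtained the same order for each fixed $k$. For growing $k$, Basu, Rödl and Sales [1] proved that whp
$$\Omega\Big(\frac{n^2}{k^3\log^2n}\Big)\le\theta_k(G(n,1/2))\le O\Big(\frac{n^2}{k^{1-4\varepsilon}\log^2n}\Big).$$
Their lower bound holds for $k<n^{1/2-\varepsilon}$ and their upper bound for $(\log\log n)^{1/\varepsilon}\le k\le\log n$.

Füredi and Kantor [6] showed that $\mathrm{cc}_\Delta(G(n,p))=\Theta(n/\log n)$. Guo, Patton and Warnke [8] showed that $\mathrm{cp}(G(n,p))=\Theta(n^2/\log^2n)$ and $\dim_P(G(n,p))=\Theta(n/\log n)$. Later work [9, 12] treats sparse random graphs. To our knowledge, none of the leading constants was known for any fixed $p$.

### New results

Let $f_j(x)=\sum_{0\le i<j}x^i/i!$. Define $x_0$ by $\mathbb P(\mathrm{Po}(x_0)\ge k)=p$, and put
$$\psi(x)=p\log\big(e^x-f_k(x)\big)+q\log f_k(x),\qquad c_k(p)=\sup_{x>x_0}\ \big(x\psi'(x)-\psi(x)\big)\log\frac1{\psi'(x)}.$$

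**Theorem 1.** *If $1\le k=k(n)\le n^{o(1)}$, then whp*
$$\theta_k(G(n,p))=(1+o(1))\,c_k(p)\,\frac{n^2}{\log^2n}.$$
*The constants satisfy*
$$c_1(p)=\max_{p<\gamma<1}\ \gamma\,h(p/\gamma)\log\frac1\gamma,\qquad c_k(p)\sim\frac{h(p)^2}{4k}\quad(k\to\infty).$$
*Moreover, if $k\to\infty$ and $k=o(n)$, then whp $\theta_k(G(n,p))\ge(1-o(1))\dfrac{h(p)^2n^2}{4k\log^2(n/k)}$.*

**Theorem 2.**

*(a) Each of $\dim_P(G(n,p))$, $\mathrm{cc}'(G(n,p))$ and $\mathrm{cc}_\Delta(G(n,p))$ is whp $(1+o(1))\dfrac{h(p)\,n}{2\log n}$.*

*(b) If $p\le e(1-p)^2$, that is, $p\le0.5501\ldots$, then whp $\mathrm{cp}(G(n,p))=(1+o(1))\dfrac{p\log^2(e/p)}4\cdot\dfrac{n^2}{\log^2n}$.*

Taking $p=1/2$ gives the following values for almost all graphs.

| Parameter | Asymptotic value |
|---|---|
| clique cover number | $0.1520\ldots\cdot n^2/\log^2n$ |
| $\theta_k$, for $k\to\infty$ and $k\le n^{o(1)}$ | $n^2/(4k\log_2^2n)$ |
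| clique partition number | $\frac18(1+\log2)^2\,n^2/\log^2n$ |
| Prague dimension | $n/(2\log_2n)$ |

We do not determine $\theta_k$ for $k=n^{\Omega(1)}$, or $\mathrm{cp}$ for larger $p$.

### The method

For $k=1$ the lower bound has a short explanation. View $G$ as a random subgraph of $\Gamma=G(n,\gamma)$. Given $\Gamma$, the graph $G$ has entropy about $\gamma h(p/\gamma)N$. But $\Gamma$ has only $\exp\big((1+o(1))\log^2n/(2\log(1/\gamma))\big)$ cliques, and a cover of $G$ is a list of such cliques. For general $k$ we add a potential function, which uses entropic regularisation as in online learning, and a weighted form of the Kleitman–Winston argument [10].

The upper bound is a nibble [13] with equalising coin flips, as in [8]. It has two further features.

First, the sets available to an ordinary nibble shrink as the process goes on, which loses in the constant. We stagger the process so that each set contains pairs from all stages in equal proportions. Only the average cost of a stage then matters. This idea is borrowed from spatial coupling in coding theory [7, 11].

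Second, we work in blocks of vertex classes, any two blocks sharing at most two classes. The data seen by each block are then exactly independent, so errors do not accumulate.

## 2. Lower bounds

### 2.1 Preliminaries

Partial sums of a log-concave sequence are log-concave, so $f_{j-1}^2\ge f_jf_{j-2}$. Since $f_j'=f_{j-1}$, the ratio $\phi_j(u)=f_{j-1}(u)/f_j(u)$ is nondecreasing in $j\ge1$ and nonincreasing in $u\ge0$. In particular $\log f_j$ is concave. Also $0\le\phi_j\le1$ and $u\phi_j(u)\le j$.

Given $k$ and $x>0$, put
$$\bar w=\phi_k(x)<1,\qquad \Lambda=\log f_k(x)-x\bar w=\max_{u\ge0}\big(\log f_k(u)-u\bar w\big)\ge0. \tag{1}$$
Write $\beta(x)=-\log\psi'(x)$ and $g(x)=x\psi'(x)-\psi(x)$, so that $c_k(p)=\sup_{x>x_0}\beta(x)g(x)$.

For $x\ge x_0$, let $\alpha=1-p/\mathbb P(\mathrm{Po}(x)\ge k)$, which lies in $[0,q)$. Substituting $p/(1-\alpha)=1-e^{-x}f_k(x)$ gives
$$\psi'(x)=1-\alpha+\alpha\bar w,\qquad g(x)=(1-\alpha)\,h\Big(\frac p{1-\alpha}\Big)-\alpha\Lambda. \tag{2}$$
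For $k=1$ we have $\bar w=\Lambda=0$, and setting $\gamma=1-\alpha$ gives the stated formula for $c_1(p)$.

### 2.2 Counting lists of sets

For weights $w_e$ on pairs, write $w(C)=\prod_{e\subseteq C}w_e$. Let $t_0=\log^{3/2}n$ and $s_0=\lceil\log^7n\rceil$.

**Lemma 3.** *Fix $\beta>0$. Suppose that weights $w_e\in[0,1]$ on the pairs of $[n]$ have average at most $e^{-\beta}+o(1)$ inside every $s_0$-set. Then*
$$\sum_{|C|\le t_0}w(C)\le\exp\Big((1+o(1))\frac{\log^2n}{2\beta}\Big).$$

*Proof.* By continuity in $\beta$, we may assume that the averages are at most $\gamma=e^{-\beta}$. Then every vertex set $X$ satisfies
$$2\sum_{e\subseteq X}w_e\le\gamma|X|(|X|-1)+s_0|X|.$$
Let $a:[n]\to[0,1]$ have sum $|a|>0$. Apply this inequality to a random set containing each $v$ independently with probability $a(v)$, and take expectations. It follows that some $v$ with $a(v)>0$ has $\sum_{u\ne v}w_{uv}a(u)\le\gamma|a|+s_0$.

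Let $S_j(M)$ be the maximum of $\sum_{|C|=j}w(C)\prod_{u\in C}a(u)$ over all $a$ with $|a|\le M$. The sets containing the vertex $v$ just found contribute at most $a(v)S_{j-1}(\gamma M+s_0)$. Set $a(v)=0$ and repeat. This gives $S_j(M)\le M\,S_{j-1}(\gamma M+s_0)$. Hence, for $j\le t_0$,
$$S_j(n)\le\prod_{i<j}\Big(\gamma^in+\frac{s_0}{1-\gamma}\Big)\le e^{O(t_0\log s_0)}\prod_{i\ge0}\max(1,\gamma^in)=\exp\Big((1+o(1))\frac{\log^2n}{2\beta}\Big).$$
Summing over $j$ proves the lemma. ∎

Call a graph on $[n]$ *$\alpha$-uniform* if every set of at least $t_0$ vertices spans density $\alpha+o(1)$, uniformly. By Chernoff's bound, $G(n,\alpha)$ is whp $\alpha$-uniform.

**Lemma 4.** *Fix $k\ge1$, $x,c>0$, $\sigma\ge0$ and $\alpha\in(0,1]$, with $\alpha<1$ if $k=1$. Define $\bar w,\Lambda$ by (1), and let $\beta=\sigma-\log(1-\alpha+\alpha\bar w)$. Let $F$ be $\alpha$-uniform and $m=\lfloor cn^2/\log^2n\rfloor$. Then*
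$$\sum_{(C_1,\dots,C_m)}\exp\Big(-\sigma\sum_i\binom{|C_i|}2\Big)\le\exp\Big(\Big(\frac c\beta+\alpha\Lambda+o(1)\Big)N\Big),$$
*where the sum is over the lists of vertex sets that cover each edge of $F$ at most $k-1$ times.*

*Proof.* Call a set *large* if it has more than $t_0$ vertices. A large set $C$ spans $\Omega(|C|^2)$ edges of $F$, so the large sets in a list have total size $O(N/t_0)$. They and their positions can therefore be chosen in $e^{o(N)}$ ways. Fix them, and add the other sets one at a time. The *state* $z:E(F)\to\{0,\dots,k-1\}$ records how often each edge of $F$ has been covered so far.

*The potential.* Let $\kappa=\log^5n$ and $y_0=1/\binom n{s_0}$. For a nonnegative vector $y=(y_U)$ indexed by the $s_0$-sets, put $u_e=\sum_{U\supseteq e}y_U$. Define
$$\Psi(z)=\max_{y\ge0}\Big\{\sum_{e\in F}\big(\log f_{k-z_e}(u_e)-\bar wu_e\big)-\kappa\sum_Uy_U\Big(\log\frac{y_U}{y_0}-1\Big)\Big\}.$$
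Taking $y=0$ shows that $\Psi\ge0$, and (1) shows that $\Psi\le\Lambda|E(F)|+\kappa$.

The objective is strictly concave, and its unique maximiser $y$ has positive entries. At this maximiser put
$$w_e=\phi_{k-z_e}(u_e),\qquad\Delta_U=\sum_{e\in F,\ e\subseteq U}(w_e-\bar w).$$
The first-order conditions say that $y_U=y_0e^{\Delta_U/\kappa}$. If $y_U\ge x$, then $w_e\le\phi_k(x)=\bar w$ for every edge $e$ of $F$ inside $U$, so $\Delta_U\le0$. Thus in every case
$$\Delta_U\le\kappa\log(x/y_0)=O(\kappa s_0\log n)=o(s_0^2).$$

Define weights $\hat w^z_e=e^{-\sigma}w_e$ for $e\in F$, and $\hat w^z_e=e^{-\sigma}$ otherwise. Their average in each $s_0$-set is at most $e^{-\beta}+o(1)$. So Lemma 3 applies to $\hat w^z$, uniformly in $z$.

*One step.* Suppose that adding a set $C$ with $|C|\le t_0$ changes the state from $z$ to $z'$. Keeping $y$ fixed, put $w'_e=\phi_{k-z'_e}(u_e)\le w_e$, and define $\Delta'_U$ from $w'$ as above.

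In the definition of $\Psi(z')$, bound each concave function $\log f_{k-z'_e}$ by its tangent at $u_e$. The maximisation then separates over $U$ and gives
$$\Psi(z')\le\sum_{e\in F}\big(\log f_{k-z'_e}(u_e)-w'_eu_e\big)+\kappa\sum_Uy_0e^{\Delta'_U/\kappa}.$$
The same formula without primes equals $\Psi(z)$.

Put $D_U=\Delta_U-\Delta'_U\in[0,t_0^2]$. Then
$$\sum_Uy_UD_U=\sum_{e\in F}u_e(w_e-w_e')\le kt_0^2.$$
Subtracting the two formulas and using $e^{-s}-1\le-s+s^2$ for $s\ge0$, we get
$$\Psi(z')-\Psi(z)\le\sum_{e\in F,\ e\subseteq C}\log w_e+\frac1\kappa\sum_Uy_UD_U^2\le\sum_{e\in F,\ e\subseteq C}\log w_e+k\log n.$$
Equivalently, $e^{-\sigma\binom{|C|}2}\le n^k\,e^{\Psi(z)-\Psi(z')}\,\hat w^z(C)$.

*Summation.* Multiply these inequalities along the list, noting that $n^{km}=e^{o(N)}$. The summand in the lemma is at most $e^{(\alpha\Lambda+o(1))N}\prod_i\hat w^{z_i}(C_i)$. Here the product is over the sets that are not large, and $z_i$ is the state before $C_i$ is added. Sum over these sets from last to first using Lemma 3. This contributes a factor of at most
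$$\exp\big((1+o(1))m\log^2n/(2\beta)\big)=e^{(c/\beta+o(1))N}.\qquad∎$$

### 2.3 The lower bounds in Theorems 1 and 2

Each graph with $(p+o(1))N$ edges has probability $e^{-(h(p)+o(1))N}$. So $G\sim G(n,p)$ whp avoids any given family of at most $e^{(h(p)-\Omega(1))N}$ such graphs. Note also that a $k$-cover determines its graph, and that a short cover can be padded with empty sets.

**Fixed $k$.** Fix $x>x_0$ and $c<\beta(x)g(x)$, and take $\alpha$ as in (2). Form $F$ by keeping each non-edge of $G$ independently with probability $\alpha/q$. Then $F\sim G(n,\alpha)$. Given $F$, each pair outside $F$ is an edge of $G$ independently with probability $p/(1-\alpha)$.

Hence whp $F$ is $\alpha$-uniform and, by (2), the conditional probability of $G$ given $F$ is $e^{-(g(x)+\alpha\Lambda+o(1))N}$. By Lemma 4 with $\sigma=0$, at most $e^{(c/\beta(x)+\alpha\Lambda+o(1))N}$ graphs edge-disjoint from $F$ have $\theta_k\le cn^2/\log^2n$. So whp $G$ is not one of them. This proves that whp $\theta_k(G)\ge(c_k(p)-o(1))n^2/\log^2n$.

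**Growing $k=o(n)$.** Fix $c<h(p)^2/4$ and let $m=\lfloor cn^2/(k\log^2(n/k))\rfloor$. Since $k\to\infty$, we have $m\log^2n=o(kn^2)$.

For each fixed $\varepsilon>0$, whp every vertex set $C$ spans at least $(1-\varepsilon)q|C|^2/2-O_\varepsilon(\log^2n)$ non-edges. Each of the $(q+o(1))N$ non-edges is covered fewer than $k$ times. So whp every $k$-cover with $m$ sets has $\sum|C_i|^2\le(1+o(1))kn^2$. By Cauchy–Schwarz,
$$\sum|C_i|\le T:=(1+o(1))n\sqrt{mk}.$$
The number of $n\times m$ zero-one matrices with at most $T$ ones is at most $(emn/T)^T\le e^{(2\sqrt c+o(1))N}$. Since $2\sqrt c<h(p)$, whp $\theta_k(G)>m$.

**Clique partitions.** Apply Lemma 4 with $F=K_n$, $\alpha=1$, $k=2$ and $x=p/q$. Then $\bar w=q$ and $\Lambda=\log(1/q)-p$. Take $\beta=\frac12\log(e/p)$, so that $\sigma=\beta-\log(1/q)$. The hypothesis $p\le eq^2$ says exactly that $\sigma\ge0$.

A clique partition of a graph with $(p+o(1))N$ edges contributes $e^{-(\sigma p+o(1))N}$ to the sum in Lemma 4. So at most $e^{(c/\beta+\Lambda+\sigma p+o(1))N}$ such graphs have $\mathrm{cp}\le cn^2/\log^2n$. Since $h(p)-\Lambda-\sigma p=p\beta$, whp $\mathrm{cp}(G)\ge(p\beta^2-o(1))n^2/\log^2n$.

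**The parameter $\mathrm{cc}_\Delta$.** This is the standard counting bound. A cover using each vertex at most $d$ times can be written as a word of at most $dn$ vertices, with the end of each clique marked. There are at most $(2n)^{dn+1}$ such words. Hence whp $\mathrm{cc}_\Delta(G)\ge(1-o(1))h(p)n/(2\log n)$.

## 3. The construction

### 3.1 A fractional packing in one block

Consider $t$ disjoint vertex classes, each of size $\nu\to\infty$. A *transversal* contains exactly one vertex from each class. A *partial transversal* contains at most one. A *cross pair* joins two different classes.

**Lemma 5.** *Fix $\eta,\delta\in(0,1/3)$, and let $t,W_*\le\nu^{o(1)}$. Give the cross pairs independent random weights $W_e\in[0,W_*]$ of mean $1$. Suppose that every partial transversal $S$ satisfies*
$$\sum_{e\subseteq S}\frac1\eta\log\mathbb EW_e^{1+\eta}\le(1-3\delta)|S|\log\nu. \tag{3}$$
*Then, for large $\nu$, there is a function $X\ge0$ on transversals, determined by the weights, such that*
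$$\nu^{2-t}\sum_{C\supseteq e}X(C)\le W_e\ \text{ for every cross pair } e,\qquad \mathbb E\Big[\nu^{-t}\sum_CX(C)\Big]\ge1-\nu^{-\eta\delta/3}.$$

*Proof.* Put $X_0(C)=W(C)$ if $W(S)\le\nu^{(1-2\delta)|S|}$ for all $S\subseteq C$, and put $X_0(C)=0$ otherwise. By independence and (3),
$$\mathbb E[W(C)-X_0(C)]\le\sum_{S\subseteq C,\ |S|\ge2}\frac{\mathbb EW(S)^{1+\eta}}{\nu^{\eta(1-2\delta)|S|}}\le\sum_{s\ge2}t^s\nu^{-\eta\delta s}\le\nu^{-\eta\delta}. \tag{4}$$

Let $Y_e=\nu^{2-t}\sum_{C\supseteq e}X_0(C)$. To bound $\mathbb EY_e^2$, take independent uniform transversals $C,C'\supseteq e$ and let $S=C\cap C'$. The probability that $|S|=s$ is at most $(t/\nu)^{s-2}$.

The product $W(C)W(C')$ equals $W(S)$ times a product of distinct weights, and the latter product has mean 1. So the expectation of $X_0(C)X_0(C')$ over the weights is at most $\mathbb EW_e^2$ if $s=2$. In general it is at most $\min(W_*^{s^2},\nu^{(1-2\delta)s})$. Use the first term of this minimum for $3\le s\le2/\delta$ and the second for $s>2/\delta$. This gives
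$$\mathbb EY_e^2\le\mathbb EW_e^2+\nu^{-1+o(1)}.$$

Since $\mathbb E[W_eW(C)]=\mathbb EW_e^2$ for $C\supseteq e$, inequality (4) also gives $\mathbb E[W_eY_e]\ge\mathbb EW_e^2-W_*\nu^{-\eta\delta}$. Therefore
$$\mathbb E(Y_e-W_e)^2\le\nu^{-\eta\delta+o(1)}.$$

Now go through the cross pairs in a fixed order. Whenever the required inequality fails at $e$, scale down the values on the transversals containing $e$ until equality holds. Call the result $X$. The normalised total $\nu^{-t}\sum_CX_0(C)$ decreases by at most $\nu^{-2}\sum_e(Y_e-W_e)_+$. This has expectation at most $t^2\nu^{-\eta\delta/2+o(1)}$. Together with (4), this proves the lemma. ∎

### 3.2 Running a schedule

A *schedule* is a sequence of $t$-subsets, called *blocks*, of a finite set $\Omega$ of *points*, with the following properties.

- Any two blocks of the sequence share at most two points.
- For each block $B$, each pair of points $xy\subseteq B$ is assigned a positive integer $j(B,xy)$, called its *slot*. For fixed $xy$, the slots strictly increase along the sequence.

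Replace each point $x$ by a class $V_x$ of $\nu$ vertices. For each pair $e$ of vertices, prescribe the law of a *record*. This is a finite random sequence of bits $(G_e,b_{e,1},b_{e,2},\dots)$ with $\mathbb Eb_{e,j}=\rho$ for every $j$. It must be long enough to contain all slots assigned to the corresponding pair of points. Put
$$Z_e=\sum_jb_{e,j},\qquad P_{e,j}=\mathbb P(b_{e,j}=1\mid G_e,b_{e,1},\dots,b_{e,j-1}),\qquad W_{e,j}=P_{e,j}/\rho.$$
The *weight* in block $B$ of a pair $e$ between $V_x$ and $V_y$ is $W_{e,j(B,xy)}$.

**Lemma 6.** *Fix $\eta,\delta\in(0,1/3)$, and let $t,1/\rho\le\nu^{o(1)}$. Suppose that a schedule has $M$ blocks and that the weights in each block satisfy (3). Then the records and a family $\mathcal C$ of transversals of blocks can be sampled jointly so that:*

1. *the bits $G_e$ are independent, and each record has its prescribed law;*
2. *each pair $e$ lies in at most $Z_e$ members of $\mathcal C$;*
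3. $\mathbb E|\mathcal C|\ge(1-\nu^{-\eta\delta/3})M\rho\nu^2-\sum_{e,j}\mathbb EP_{e,j}^2$.

*Proof.* Sample the bits $G_e$ independently. Then process the blocks in order, as follows.

(i) For each cross pair $e$ of the current block, with slot $j$, generate any missing bits before position $j$ from their conditional law. Do this independently for different pairs. This determines $P_e=P_{e,j}$ and $W_e=W_{e,j}$.

(ii) Compute $X$ from these weights as in Lemma 5. Independently for each transversal $C$ of the block, take a Poisson number of copies of $C$, with mean $\rho\nu^{2-t}X(C)$. The number $\xi_e$ of copies containing $e$ is then Poisson with some mean $a_e\le P_e$. If $\xi_e\ge1$, set $b_{e,j}=1$. Otherwise set $b_{e,j}=0$ with probability $(1-P_e)e^{a_e}\le1$, using an independent coin, and set $b_{e,j}=1$ with the remaining probability.

At the end, generate all remaining bits as in (i).

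Given the entire past, step (ii) sets $b_{e,j}=1$ with probability exactly $P_e$. This proves property 1.

Now fix two points $x,y$ of the current block. Each transversal contains exactly one pair between $V_x$ and $V_y$. So the new bits on these pairs depend on disjoint sets of Poisson variables and coins. They are therefore conditionally independent given the past.

Fix a block $B$. An earlier block shares at most one pair of points with $B$. Thus every step before step (ii) of $B$ extends the records of a deterministic set of cross pairs of $B$. Given the past, it does so independently and with the prescribed conditional laws. By induction over the steps, the revealed parts of the records on the cross pairs of $B$ are mutually independent.

Hence Lemma 5 applies to $B$, and the expected number of copies chosen in $B$ is at least $(1-\nu^{-\eta\delta/3})\rho\nu^2$.

Finally, delete every copy that shares a pair with another copy from the same block. The expected number deleted in a block is at most $\sum_e\mathbb E[\xi_e(\xi_e-1)]\le\sum_e\mathbb EP_e^2$. The surviving copies form a family with properties 2 and 3. ∎

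### 3.3 A staggered schedule

**Lemma 7.** *Let $t$ be a large odd integer, $\ell=t^8$ and $L=\ell(t-1)/2$. There is a schedule on $R$ points, where $t^{180}\le R\le t^{181}$, with*
$$M\ge(1-2t^{-3})\,L\binom R2\Big/\binom t2$$
*blocks and the following property. In every block, for each $1\le i\le(t-1)/2$, every point lies in exactly two pairs whose slot is in $((i-1)\ell,i\ell]$.*

*Proof.* **Positions.** For $a\in[t]$, choose $\zeta_a\in\mathbb Z^2$ within distance 1 of $t^3(\cos\frac{2\pi a}t,\sin\frac{2\pi a}t)$. If $a$ and $b$ have cyclic distance $i$ modulo $t$, then
$$\zeta_a\cdot\zeta_b=t^6\cos(2\pi i/t)+O(t^3).$$
Consecutive cosines differ by $\Omega(t^{-2})$. So a larger cyclic distance gives a strictly smaller inner product. Also $|\zeta_a\cdot\zeta_b|\le2t^6$.

**Points and slopes.** Choose a prime $r\in[t^{20},2t^{20}]$, and let $\Omega=\mathbb F_r\times\mathbb F_r^8$, so that $R=r^9$. On $\mathbb F_r^8=\mathbb F_r^4\times\mathbb F_r^4$ use the symplectic form $\omega((u,v),(u',v'))=u\cdot v'-u'\cdot v$.

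For $x\ne x'$, define the *slope* of the unordered pair $\{(x,\mathbf v),(x',\mathbf v')\}$ to be $\omega(\mathbf v,\mathbf v')/(x-x')$. Each nonzero slope belongs to exactly
$$N_0=\tfrac12r(r-1)(r^8-1)r^7=(1+O(1/r))\tbinom R2/r$$
pairs.

Let $\mathcal G$ be the group of maps $(x,\mathbf v)\mapsto(cx+d,A\mathbf v)$, where $c\ne0$ and $A$ is a linear map that multiplies $\omega$ by $c$. This group preserves slopes. It is transitive on the ordered pairs of each nonzero slope: first move $(x,x')$ to $(1,0)$, and then apply Witt's extension theorem.

**Templates.** For each integer *time* $\tau$ with $2t^6<\tau<r-2t^6$, define a template of $t$ points by
$$y_a=(a,\mathbf v_a),\qquad \mathbf v_a=\big((a,\,a\zeta_a,\,a^2),\ (\tau,\,\zeta_a,\,0)\big),\qquad a\in[t].$$
The slope of $y_ay_b$ is $\tau+\zeta_a\cdot\zeta_b$, an integer in $[1,r-1]$. Any three of the vectors $\mathbf v_a$ are linearly independent, as the coordinates $\tau,a,a^2$ show.

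For each time take $M_0=\lfloor(1-t^{-3})\ell N_0/t\rfloor$ images of the template under independent uniform elements of $\mathcal G$. List these samples in order of time.

**Pairs.** A pair of slope $\sigma\in[1,r-1]$ can occupy positions $\{a,b\}$ only at time $\sigma-\zeta_a\cdot\zeta_b$. It does so with probability $1/N_0$ in each sample of that time. In particular, the cyclic distances at which a given pair occurs are nondecreasing along the list.

The number of its occurrences at distance $i$ is a sum of independent indicators, with mean at most $tM_0/N_0\le(1-t^{-3})\ell$. By Chernoff's bound, it exceeds $\ell$ with probability at most $e^{-t^2/3}$. A union bound shows that, with probability $1-o(1)$, no pair occurs more than $\ell$ times at any distance.

**Triples.** Let $a,b,c$ be distinct positions. The stabiliser of $y_a$ and $y_b$ contains the symplectic group of $\langle\mathbf v_a,\mathbf v_b\rangle^\perp$. The vector $\mathbf v_c$ has a nonzero component in this six-dimensional space. So the orbit of $y_c$ under the stabiliser has at least $r^6-1\ge r$ elements.

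Thus the expected number of samples containing three given points is at most $t^3M_0/(N_0r)\le t^2\ell/r$. A given sample therefore shares three points with another sample with probability at most $t^5\ell/r\le t^{-7}$. By Markov's inequality, with probability at least $1/2$ at most a fraction $2t^{-7}$ of the samples do so.

**Slots.** Fix an outcome with both properties, and delete the samples that share three points with another. At least $(1-2t^{-3})\ell\binom R2/t$ samples remain, which is the required number. Give slot $(i-1)\ell+u$ to the $u$-th occurrence of a pair at distance $i$. The slots of each pair then strictly increase. Every position has exactly two others at each cyclic distance, which gives the last property. ∎

### 3.4 The cost of a record

Let $\mu$ be a law on the nonnegative integers with $\mu([k,\infty))=p$ and mean $\lambda$. Note that $\lambda\ge p$. Define
$$J=J(\mu)=h(p)+\mathrm{KL}(\mu\,\|\,\mathrm{Po}(\lambda)).$$
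Both $\mu$ and $k$ may depend on $n$. We assume that, for some constant $D\ge1$,
$$\mu\text{ is supported on }[0,D\lambda]\quad\text{and}\quad J\le D. \tag{5}$$

Define a record as follows. Sample $Z\sim\mu$, let $G_e=\mathbf 1[Z\ge k]$, and let $(b_1,\dots,b_L)$ be the indicator vector of a uniform $Z$-subset of $[L]$. Then $\rho=\lambda/L$. We write $P_j,W_j$ for $P_{e,j},W_{e,j}$.

**Lemma 8.** *Fix $\varepsilon>0$, assume (5), and let $L/\lambda^2\to\infty$. There is $\eta=\eta(p,D,\varepsilon)\in(0,1/4]$ such that the numbers $d_j=\eta^{-1}\log\mathbb EW_j^{1+\eta}$ eventually satisfy*
$$0\le d_1\le\dots\le d_L\le\log(1/\rho),\qquad \rho\sum_jd_j\le(1+\varepsilon)J.$$
*Also $\sum_j\mathbb EP_j^2\le D\lambda\rho\log(eL)$.*

*Proof.* By exchangeability, $P_j=\mathbb E[b_L\mid G_e,b_1,\dots,b_{j-1}]$. So $(W_j)$ is a martingale of mean 1, bounded by $1/\rho$. This gives the first assertion.

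Let $u=L-j+1$ and $T_u=b_j+\dots+b_L$. Exchangeability also gives
$$P_j=\mathbb E[T_u/u\mid G_e,b_1,\dots,b_{j-1}]\le D\lambda/u. \tag{6}$$
Since $\mathbb EP_j=\rho$, this gives the last assertion. It remains to bound $\rho\sum_jd_j$.

*Entropy.* By the chain rule and the inequality $h(P)\le P-P\log P$,
$$H(Z)-h(p)+\mathbb E\log\binom LZ=H(b_1,\dots,b_L\mid G_e)\le\lambda-\sum_j\mathbb E[P_j\log P_j].$$
We have $\log\binom LZ=Z\log L-\log Z!+o(1)$ uniformly, and
$$\mathrm{KL}(\mu\,\|\,\mathrm{Po}(\lambda))=\lambda-\lambda\log\lambda+\mathbb E\log Z!-H(Z).$$
With $\Phi(w)=w\log w-w+1\ge0$, it follows that
$$\rho\sum_j\mathbb E\Phi(W_j)=\sum_j\mathbb E[P_j\log P_j]+\lambda\log\frac L\lambda\le J+o(1). \tag{7}$$

*Large weights.* Put $a=2eD$. A union bound gives $\mathbb P(T_u\ge i)\le(eD\rho u/i)^i$. By (6) and Jensen's inequality,
$$\mathbb E(W_j-a)_+^{3/2}\le\sum_{i>a\rho u}\Big(\frac i{\rho u}\Big)^{3/2}\Big(\frac{eD\rho u}i\Big)^i\le eD\sum_{i>\rho u}2^{1-i}\Big(\frac i{\rho u}\Big)^{1/2}.$$
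Since $\rho\sum_{1\le u\le i/\rho}(i/(\rho u))^{1/2}\le2i$, we obtain
$$\rho\sum_j\mathbb E(W_j-a)_+^{3/2}\le8eD. \tag{8}$$

*Comparison.* Taylor's formula at $w=1$, with integral remainder, gives
$$w^{1+\eta}-1-(1+\eta)(w-1)\le\eta(1+\eta)\max(1,w)^\eta\,\Phi(w).$$
For $w>2a$ and $\eta\le1/4$ we have $(w^\eta-1)\Phi(w)\le\eta w^{1+\eta}\log^2w=O(\eta)(w-a)^{3/2}$. Using $\log s\le s-1$ and $\mathbb EW_j=1$, we conclude that
$$d_j\le(1+\eta)(2a)^\eta\,\mathbb E\Phi(W_j)+O(\eta)\,\mathbb E(W_j-a)_+^{3/2}.$$
Now sum over $j$, apply (7) and (8), and take $\eta$ small. Since $J\ge h(p)$, the result is at most $(1+\varepsilon)J$. ∎

### 3.5 The general upper bound

**Proposition 9.** *Assume (5) and $\lambda\le n^{o(1)}$. Then*
$$\mathbb E\,\theta_k(G(n,p))\le(1+o(1))\frac{J^2}{4\lambda}\cdot\frac{n^2}{\log^2n}.$$
*If $k=1$ and $\mu$ is Bernoulli$(p)$, the same bound holds for $\mathrm{cp}$.*

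*Proof.* Fix a small $\varepsilon>0$ and choose an odd integer
$$t\sim(1-2\varepsilon)\frac{2\lambda\log n}J.$$
Then $t\to\infty$, $\lambda=o(t)$ and $t=n^{o(1)}$. Take the schedule of Lemma 7, which has $R=n^{o(1)}$ points.

The parameters $\theta_k$, $\mathrm{cp}$ and $\mathrm{cc}'$ do not increase on passing to an induced subgraph. So we may add fewer than $R$ vertices and assume that $n=R\nu$. Then $\log\nu\sim\log n$. Give every pair of vertices the record of §3.4, and take $\eta$ from Lemma 8.

Consider one point of one block. Since $d_j$ is nondecreasing, the sum of $d_j$ over the slots of the $t-1$ pairs at this point is at most
$$2\sum_{i=1}^{(t-1)/2}d_{i\ell}\le\frac2\ell\sum_{j=1}^Ld_j+2d_L\le\frac{(t-1)(1+\varepsilon)J}\lambda+2\log\frac1\rho\le2(1-\varepsilon)\log\nu. \tag{9}$$
Summing over the vertices of a partial transversal $S$ and dividing by two, we see that the left side of (3) is at most $(1-\varepsilon)|S|\log\nu$. So (3) holds with $\delta=\varepsilon/6$.

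Apply Lemma 6. The bits $G_e$ form a graph $G\sim G(n,p)$, and $e\in E(G)$ if and only if $Z_e\ge k$. By Lemmas 7 and 8,
$$\binom t2M\rho\nu^2\ge(1-O(t^{-3}))\lambda N,\qquad\binom t2\sum_{e,j}\mathbb EP_{e,j}^2=O(\lambda N/t^3).$$
Since also $\nu^{-\eta\delta/3}\le t^{-3}$, it follows that
$$\mathbb E\Big[\sum_eZ_e-\binom t2|\mathcal C|\Big]=O(\lambda N/t^3). \tag{10}$$

Add two-element sets to $\mathcal C$ until every pair $e$ is covered exactly $Z_e$ times. The result is a $k$-cover of $G$, and in the Bernoulli case it is a clique partition. By (10), its expected size is at most
$$\frac{\lambda N}{\binom t2}+O\Big(\frac{\lambda N}{t^3}\Big)=\frac{1+o(1)}{(1-2\varepsilon)^2}\cdot\frac{J^2}{4\lambda}\cdot\frac{n^2}{\log^2n}.$$
Letting $\varepsilon\to0$ finishes the proof. ∎

## 4. Proofs of Theorems 1 and 2(b)

If nonnegative random variables satisfy $X_n\ge1-o(1)$ whp and $\mathbb EX_n\le1+o(1)$, then $X_n\to1$ in probability. So it suffices to match each lower bound of §2.3 using Proposition 9.

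**Fixed $k$.** For $x>x_0$ define
$$\mu_x(j)=\frac{q\,x^j}{j!\,f_k(x)}\quad(j<k),\qquad\mu_x(j)=\frac{p\,x^j}{j!\,(e^x-f_k(x))}\quad(j\ge k).$$
Its mean is $\lambda=x\psi'(x)$, and
$$J(\mu_x)=\lambda\log x-\psi(x)+\lambda-\lambda\log\lambda=\lambda\beta(x)+g(x).$$

By (2), at $x=x_0$ we have $\beta=0$ and $g=h(p)>0$. As $x\to\infty$, we have $\psi'(x)\to p$ and hence $\lambda\beta\to\infty$, while $g\le\log2$. So some $x>x_0$ satisfies $g=\lambda\beta$. For this $x$,
$$\frac{J^2}{4\lambda}=\lambda\beta^2=\beta g\le c_k(p).$$

Apply Proposition 9 to the law of $\min(Z,K)$, where $Z\sim\mu_x$ and $K\ge k$ is a constant. As $K\to\infty$, its mean and its value of $J$ tend to those of $\mu_x$. This proves Theorem 1 for fixed $k$.

**Growing $k\le n^{o(1)}$.** Here $x_0\sim k$. Let $\mu$ be the law of $\min(Y,2k)$, where $Y\sim\mathrm{Po}(x_0)$. Then $\lambda\sim k$. Among Poisson laws, the one with mean $\lambda$ minimises the divergence from $\mu$. Hence
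$$\mathrm{KL}(\mu\,\|\,\mathrm{Po}(\lambda))\le\mathrm{KL}(\mu\,\|\,\mathrm{Po}(x_0))=\mathbb P(Y\ge2k)\log\frac{\mathbb P(Y\ge2k)}{\mathbb P(Y=2k)}=o(1).$$
So (5) holds and $J^2/(4\lambda)\sim h(p)^2/(4k)$. This matches the lower bound.

The fixed-$k$ formula remains valid when $k(n)$ tends to infinity sufficiently slowly, taking every integer value. Comparing the two formulas gives $c_k(p)\sim h(p)^2/(4k)$. Finally, every sequence $k(n)$ has a subsequence that is constant or tends to infinity. Theorem 1 follows. ∎

**Clique partitions.** For the Bernoulli$(p)$ law, $\lambda=p$ and $J=p\log(e/p)$. Thus $J^2/(4\lambda)=\frac p4\log^2(e/p)$, which matches the lower bound. This proves Theorem 2(b). ∎

## 5. Proof of Theorem 2(a)

We have $\mathrm{cc}_\Delta\le\mathrm{cc}'$, $h(p)=h(q)$, and $\dim_P(G)$ differs from $\mathrm{cc}'(\overline G)$ by at most 1. By §2.3, it therefore suffices to show that, for every small fixed $\varepsilon>0$, whp
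$$\mathrm{cc}'(G(n,p))\le(1+O(\varepsilon))\frac{h(p)n}{2\log n}. \tag{11}$$

**Step 1: a coloured cover of almost all edges.** Let $k=1$, and let $\mu$ be the law of $\min(\mathrm{Po}(\log(1/q)),K)$. Choose the constant $K$ so large that $J\le(1+\varepsilon)h(p)$. Use the setup of Proposition 9, so that $t=\Theta(\log n)$.

We treat colours as extra vertices. Add $Q=\lceil(1+\varepsilon)\lambda R/t\rceil$ new points, each representing a class of $\nu$ colours. Add one new point to each block, chosen independently and uniformly.

Each old point lies in at most $LR/(t-1)$ blocks. So the expected number of blocks containing a given old point and a given new point is at most $(1+o(1))/((1+\varepsilon)\rho)$. By Chernoff's bound and a union bound, with probability $1-o(1)$ each such pair lies in at most $L'=\lfloor1/\rho\rfloor$ blocks.

Each block shares two old points with at most $t^2L$ others. It receives the same new point as one of them with probability at most $t^2L/Q=o(t^{-3})$. We can therefore fix an assignment and delete a fraction $o(t^{-3})$ of the blocks so that the remaining enlarged blocks pairwise share at most two points. Give each new pair of points the slots $1,2,\dots$ in order. The result is a schedule with blocks of size $t+1$.

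For each colour–vertex pair, let $G_e=0$ and let $b_{e,1},\dots,b_{e,L'}$ be the indicators of disjoint events of probability $\rho$. Then $Z_e\le1$ and $P_{e,j}\le1/(L'-j+1)$, so $\sum_j\mathbb EP_{e,j}^2\le\rho\log(eL')$. Pairs of colours play no role.

The new pairs add at most $|S|\log(1/\rho)=o(|S|\log\nu)$ to the left side of (3). By (9), condition (3) still holds with $\delta=\varepsilon/6$. So Lemma 6 applies, and (10) holds as before, with the sum taken over pairs of original vertices.

Each member of $\mathcal C$ is now a clique of $G$ together with a colour. Cliques of the same colour are vertex-disjoint, because $Z_e\le1$ for colour–vertex pairs. We have obtained a random coloured family of cliques of size $O(\log n)$ with these properties:

- it uses at most $Q\nu=(1+O(\varepsilon))h(p)n/(2\log n)$ colours;
- each pair lies in $O(1)$ of the cliques in expectation;
- the expected number of uncovered edges is $O(n^2/\log^3n)$.

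By relabelling the vertices at random, we may also assume that the joint law of the graph and the family is invariant under vertex permutations.

**Step 2: making the uncovered graph have small maximum degree.** Choose a prime $s\in[\log^6n,2\log^6n]$, and add vertices so that $s^2$ divides $n$. Split the vertices into $s^2$ equal groups, indexed by the points of the affine plane $\mathbb F_s^2$.

For each line, take the subgraph of $G$ induced on its $n_1=n/s$ vertices, and resample the pairs inside groups, independently for each line. Two lines share at most one group. So the resulting graphs are independent copies of $G(n_1,p)$. Apply Step 1 independently to each.

Discard every clique that has two vertices in one group. The remaining cliques are cliques of $G$. On each line, the discarded cliques contain $O((n_1^2/s)\log^2n)$ edges in expectation. By symmetry, each vertex therefore has expected uncovered degree $O(n_1/\log^3n)$ on each of its $s+1$ lines.

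These $s+1$ degrees are independent and lie in $[0,n_1]$. By Hoeffding's inequality, their sum exceeds $n/\log^2n$ with probability $e^{-\Omega(s/\log^4n)}=o(1/n)$. Including the edges inside groups, whp the uncovered subgraph of $G$ has maximum degree at most $2n/\log^2n$. Its edges, viewed as cliques of size two, can be coloured greedily with $4n/\log^2n$ extra colours.

Parallel lines are vertex-disjoint, so they can use the same colours. There are $s+1$ parallel classes. The total number of colours is at most
$$(s+1)(1+O(\varepsilon))\frac{h(p)n_1}{2\log n_1}+\frac{4n}{\log^2n}=(1+O(\varepsilon))\frac{h(p)n}{2\log n}.$$
This proves (11) and Theorem 2(a). ∎
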